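\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\qt}{{\tilde q}}
\newcommand{\rt}{{\tilde r}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Sharp retarded Strichartz estimates]{Sharp retarded Strichartz estimates for the Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q41, 42B37}

\begin{document}

\begin{abstract}
We study the exponents for which the retarded Strichartz estimate from $L^{\qt'}_tL^{\rt'}_x$ to $L^q_tL^r_x$ holds. In two dimensions we give necessary and sufficient conditions for all finite $q,\qt$. In particular, the estimate into the forbidden endpoint space $L^2_tL^\infty_x$ is true for every admissible $(\qt,\rt)\neq(\infty,2)$, without radial symmetry or angular averaging. In every dimension $n\ge3$ we determine the range for all $2\le q,\qt<\infty$, apart from the case of equality in one new pair of conditions.
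\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Write $e^{it\Delta}$ for the free Schr\"odinger group on $\R^n$, $n\ge2$. Our subject is the retarded Strichartz estimate
\begin{equation}\label{retarded}
\Bigl\|\int_{s<t}e^{i(t-s)\Delta}F(s)\,ds\Bigr\|_{L^q_tL^r_x}\lesssim\|F\|_{L^{\qt'}_tL^{\rt'}_x},
\end{equation}
where all exponents lie in $[1,\infty]$. By duality and time reversal, its validity is unchanged when $(q,r)$ and $(\qt,\rt)$ are exchanged.

\begin{definition}
A pair $(q,r)$ is \emph{admissible} if $q,r\ge2$, $\frac1q=\frac n2(\frac12-\frac1r)$ and $(q,r,n)\ne(2,\infty,2)$. A pair with $q<\infty$ is \emph{acceptable} if $\frac1q<n(\frac12-\frac1r)$.
\end{definition}

By \cite{KT}, the estimate \eqref{retarded} holds for any two admissible pairs, and the homogeneous estimate
\begin{equation}\label{homogeneous}
\|e^{it\Delta}f\|_{L^q_tL^r_x}\lesssim\|f\|_2
\end{equation}
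holds for every admissible pair. Admissibility is necessary for \eqref{homogeneous}, but not for \eqref{retarded} \cite{CW,Kato}. The problem of finding the true range of \eqref{retarded} was raised in \cite{KT} and \cite{Tao}. For finite $q,\qt$ it is necessary that both pairs be acceptable and that
\begin{equation}\label{scaling}
\frac1q+\frac1\qt=\frac n2\Bigl(1-\frac1r-\frac1\rt\Bigr).
\end{equation}
The following sufficient conditions are due to Foschi \cite{Foschi} and Vilela \cite{Vilela}. The case $q=\qt=2$ with equality in \eqref{FV} was added by Koh \cite{Koh} and Koh and Seo \cite{KS}.

\begin{theorem}\label{known}
Let $(q,r)$, $(\qt,\rt)$ be acceptable and obey \eqref{scaling}. If $n=2$, then \eqref{retarded} holds when $r,\rt<\infty$. If $n\ge3$, and either $\frac1q+\frac1\qt<1$ or $q=\qt=2$, then \eqref{retarded} holds when
\begin{equation}\label{FV}
\frac{n-2}r\le\frac n\rt,\qquad \frac{n-2}\rt\le\frac nr.
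\end{equation}
\end{theorem}

When $n\geq 3$ the necessary conditions in \cite{Foschi,Vilela,KS} leave an open set of solutions of \eqref{scaling} undecided; see also \cite{Taggart,BCL}. When $n=2$ the missing case is that of the $L^\infty_x$ norm. Montgomery-Smith \cite{MS} disproved \eqref{homogeneous} at the forbidden endpoint $(q,r)=(2,\infty)$. Tao \cite{Tao} recovered \eqref{homogeneous} there, along with \eqref{retarded} for admissible $(\qt,\rt)$, by averaging the solution over circles.

Our first result settles the two-dimensional problem for all finite time exponents.

\begin{theorem}\label{two}
Let $n=2$ and $q,\qt<\infty$. Then \eqref{retarded} holds if and only if both pairs are acceptable, \eqref{scaling} holds, and $(r,\rt)\ne(\infty,\infty)$.
\end{theorem}

\begin{corollary}\label{forbidden}
Let $(q,r,n)=(2,\infty,2)$ and let $(\qt,\rt)$ be admissible. Then \eqref{retarded} holds if and only if $(\qt,\rt)\neq(\infty,2)$.
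\end{corollary}

In \cite{Tao} the unaveraged form of this estimate is described as false, with a reference to \cite{MS}. The counterexample of \cite{MS} applies to the pair $(\infty,2)$, for which \eqref{retarded} implies \eqref{homogeneous}. The corollary shows that no other admissible pair is affected. For instance, if $u\in L^4_{t,x}$ solves the cubic Schr\"odinger equation on $\R^2$ with $u(0)\in L^2$, then $u-e^{it\Delta}u(0)$ lies in $L^2_tL^\infty_x$, although $e^{it\Delta}u(0)$ need not.

In higher dimensions we treat all finite time exponents $q,\qt\ge2$. Here \eqref{FV} is not the true condition. It has to be replaced by
\begin{equation}\label{shell}
\frac{n-1}r-\frac n\rt\le\frac1\qt,\qquad \frac{n-1}\rt-\frac nr\le\frac1q.
\end{equation}

\begin{theorem}\label{high}
Let $n\ge3$ and $2\le q,\qt<\infty$. If \eqref{retarded} holds, then both pairs are acceptable and \eqref{scaling}, \eqref{shell} hold. Conversely, these conditions imply \eqref{retarded} when the inequalities in \eqref{shell} are strict.
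\end{theorem}

\begin{corollary}\label{double}
Let $n\ge3$, $q=\qt=2$ and $\frac1r+\frac1\rt=\frac{n-2}n$. Then \eqref{retarded} holds if $\min(r,\rt)>\frac{4n-2}{2n-3}$, and fails if $\min(r,\rt)<\frac{4n-2}{2n-3}$.
\end{corollary}

In three dimensions, Theorem \ref{known} gives this estimate for $4\le r\le12$, while the true range is $\frac{10}3<r<30$ up to its endpoints. The number $\frac{4n-2}{2n-3}$ is also the threshold for frequency-localized $L^2_tL^r_x$ estimates with radial data \cite{GW}, but we assume no symmetry.

We do not decide the case of equality in \eqref{shell}, and we do not obtain the full range when $n\ge3$ and a time exponent is less than $2$. The first part of the next proposition shows that the answer changes form exactly at the exponent $2$. The second part shows that our new estimates, unlike Theorem \ref{known}, cannot be deduced from the energy and dispersive inequalities alone.

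\begin{proposition}\label{neg}
{\rm(i)} If \eqref{retarded} holds, then
\[
\frac{n-1}r-\frac n\rt\le\min\Bigl(\frac1\qt,\ \frac14+\frac1{2\qt}\Bigr).
\]
{\rm(ii)} Suppose that \eqref{retarded} holds with $\Delta$ replaced by $\partial_1^2+\dots+\partial_{n-1}^2-\partial_n^2$. Then \eqref{FV} holds. If $n=2$, then $r$ and $\rt$ are both finite or both infinite.
\end{proposition}

The proofs sort the wave packets emitted by $F$ according to their amplitude. We show that there are few packets of large amplitude. Packets of small amplitude may carry nearly all the mass, but at later times the total amplitude passing through any one point is at most a multiple of $\|F\|_{L^1_{t,x}}$. The refined decoupling theorem of Guth, Iosevich, Ou and Wang \cite{GIOW} turns this bound into a gain over \eqref{homogeneous}. (Refinements of \eqref{homogeneous} in terms of the largest wave packet were studied for $n=1$ in \cite{WZ}.)

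Section \ref{homog} contains two estimates for free solutions made of finitely many packets. In Section \ref{local} we use them to bound the solution at unit time distance from the forcing. In Section \ref{ret} we deduce the positive parts of Theorems \ref{two} and \ref{high} by the summation argument of \cite{KT,Foschi}. The counterexamples are in Section \ref{negative}.

\section{The homogeneous estimates}\label{homog}

The constants in $\lesssim$ may depend on the dimension, on the exponents, and on a number $\eps>0$ which is arbitrary wherever it appears. In proving estimates we may assume that all forcing terms are bounded and compactly supported. We write $\chi_E$ for the indicator function of $E$.

The following definitions make sense in every dimension $n\geq 1$. Fix a smooth real function $\eta$ supported in $[-1,1]$ with $\sum_{m\in\Z}\eta(\xi-m)^2=1$. For $T=(x_T,\xi_T)\in\Z^n\times\Z^n$ define the wave packet
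\[
u_T(t,x)=(2\pi)^{-n}\int e^{i(x-x_T)\cdot\xi-it|\xi|^2}\prod_{j=1}^n\eta(\xi_j-\xi_{T,j})\,d\xi.
\]
Fourier series on cubes of side $2\pi$ show that the $u_T(0)$ form a Parseval frame. Thus
\begin{equation}\label{frame}
e^{it\Delta}f=\sum_T\langle f,u_T(0)\rangle u_T(t),\qquad \sum_T|\langle f,u_T(0)\rangle|^2=\|f\|_2^2,
\end{equation}
and $\|\sum a_Tu_T(t)\|_2\le\|a\|_{\ell^2}$ for all coefficients $a_T$. Integer translations and Galilean transformations permute the packets, up to constants of modulus one. For $0\le t\le4$ we have $|u_T|\lesssim w_T$, where
\[
w_T(t,x)=(1+|x-\ell_T(t)|)^{-10n},\qquad \ell_T(t)=x_T+2t\xi_T.
\]

\begin{lemma}\label{twopoints}
For distinct $s,t\in[0,4]$ and all $x,y\in\R^n$,
\[
\sum_Tw_T(s,y)\,w_T(t,x)\lesssim|t-s|^{-n}.
\]
\end{lemma}

\begin{proof}
The summand changes by a bounded factor when $T$ moves a bounded distance in $\R^{2n}$, so the sum is comparable to an integral. The map $T\mapsto(\ell_T(s),\ell_T(t))$ has Jacobian $(2|t-s|)^n$.
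\end{proof}

We shall use the refined decoupling theorem \cite[Theorem 4.2]{GIOW}. It was found independently by Du and Zhang, and rests on the theorem of Bourgain and Demeter \cite{BD}. In our normalization it reads as follows.

\begin{theorem}[\cite{GIOW}]\label{decoupling}
Let $2\le p\le2+\frac4n$, $\Lambda\ge2$ and $M\geq1$. Let $\T$ be a set of packets with $|T|\le\Lambda$, and let $|a_T|\le1$. Suppose that each point $(t,x)$ of a set $Y\subset[0,4]\times\R^n$ satisfies $|x-\ell_T(t)|\le\Lambda^\eps$ for at most $M$ elements of $\T$. Then
\[
\int_Y\Bigl|\sum_{T\in\T}a_Tu_T\Bigr|^p\,dx\,dt\lesssim\Lambda^\eps M^{\frac p2-1}\,\#\T.
\]
\end{theorem}

To compare with the statement in \cite{GIOW}, reduce to $|a_T|=1$ by convexity and apply the dilation $(t,x)\mapsto(\Lambda^2t,\Lambda x)$. The $u_T$ then become the usual wave packets for the paraboloid at scale $R\sim\Lambda^2$.

We need estimates in which the loss depends on the number of packets rather than on their frequencies.

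\begin{proposition}\label{few}
Let $\T$ be any set of $N$ packets, and let $v=\sum_{T\in\T}a_Tu_T$ with $|a_T|\le1$.

{\rm(i)} If $n=2$, then $\|v\|_{L^2_tL^\infty_x([0,4]\times\R^2)}\lesssim N^{\frac12+\eps}$.

{\rm(ii)} Let $n\ge2$ and $2\le p\le2+\frac4n$. If $\sum_{T\in\T}w_T\le M$ on $[2,4]\times\R^n$, then
\[
\|v\|^p_{L^p([2,4]\times\R^n)}\lesssim M^{\frac p2-1}N^{1+\eps}.
\]
\end{proposition}

\begin{proof}
We may assume $N\ge2$. Note that $M\ge1$ in (ii). Join $T,T'\in\T$ by an edge if $|T-T'|\le N^{10}$. Let $\T_\nu$ be the connected components of this graph, and let $v_\nu$ be the corresponding parts of $v$. Each component has diameter at most $\Lambda=N^{11}$.

Let $T,T'$ lie in different components. If $|\xi_T-\xi_{T'}|<N^{10}/100$, then $|\ell_T-\ell_{T'}|>2N$ throughout $[0,4]$. Otherwise the same inequality holds outside a time interval of length $O(N^{-9})$. Let $E\subset[0,4]$ be the union of these intervals over all pairs, so that $|E|\lesssim N^{-7}$.

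If $t\in[0,4]\setminus E$ and $x\in\R^n$, all packets with $|x-\ell_T(t)|\le N$ belong to a single component. Hence
\[
|v(t,x)|\lesssim\max_\nu|v_\nu(t,x)|+N^{-1}\sum_{T\in\T}w_T(t,x)^{1/2}.
\]
The last term has norm $O(1)$ in $L^p_x$ and in $L^\infty_x$. For $t\in E$ both norms of $v(t)$ are $O(N)$. Since $p\le4$, it follows that
\begin{equation}\label{components}
\|v\|_{L^2_tL^\infty_x}^2\lesssim1+\sum_\nu\|v_\nu\|_{L^2_tL^\infty_x}^2,\qquad
\|v\|_p^p\lesssim1+\sum_\nu\|v_\nu\|_p^p
\end{equation}
on any subinterval of $[0,4]$.

To estimate $v_\nu$ we may assume, after a translation and a Galilean transformation, that $|T|\le\Lambda$ on $\T_\nu$. For (i), let $2<\rho<\infty$. Bernstein's inequality, H\"older's inequality in time, and \eqref{homogeneous} give
\[
\|v_\nu\|_{L^2_tL^\infty_x}\lesssim\Lambda^{2/\rho}\|v_\nu\|_{L^2_tL^\rho_x}\lesssim\Lambda^{2/\rho}(\#\T_\nu)^{1/2}.
\]
For (ii), Theorem \ref{decoupling} applies on $Y=[2,4]\times\R^n$ with multiplicity $(2\Lambda^\eps)^{10n}M$, and gives
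\[
\|v_\nu\|_p^p\lesssim\Lambda^{O(\eps)}M^{\frac p2-1}\#\T_\nu.
\]
Insert these bounds into \eqref{components}, taking $\rho$ large and $\eps$ small.
\end{proof}

\section{The local inhomogeneous estimate}\label{local}

In this section $F$ is supported in $[0,1]\times\R^n$, and
\[
SF(t)=\int_0^1e^{i(t-s)\Delta}F(s)\,ds,\qquad 2\le t\le4.
\]
All norms of $SF$ and of its pieces are taken over $[2,4]\times\R^n$. Our aim is

\begin{proposition}\label{localprop}
{\rm(i)} If $n=2$ and $(q,r)$ is admissible with $2<r\le4$, then
\[
\|SF\|_{L^q_tL^r_x}\lesssim\|F\|_{L^2_tL^1_x}.
\]
{\rm(ii)} If $n\ge3$, $2<p\le2+\frac4n$, $2<\sigma<\infty$ and $\frac{n-1}p-\frac12<\frac n\rho<\frac{n-2}p$, then
\[
\|SF\|_{L^p_{t,x}}\lesssim\|F\|_{L^\sigma_tL^{\rho'}_x}.
\]
\end{proposition}

By \eqref{frame} we have $SF=\sum_Tc_Tu_T$, where
\[
c_T=\iint F(s,y)\overline{u_T(s,y)}\,dy\,ds.
\]
Put
\[
g(s)=\|F(s)\|_1,\qquad \delta=\int_0^1g(s)\,ds,\qquad N_\theta=\#\{T:|c_T|>\theta\}.
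\]
For $\theta\in2^\Z$ let $U_\theta$ be the sum of those terms $c_Tu_T$ for which $\theta<|c_T|\le2\theta$. Then $SF=\sum_\theta U_\theta$, and only $\theta\lesssim\delta$ occur.

For $2\le t\le4$, Lemma \ref{twopoints} gives
\[
\sum_T|c_T|\,w_T(t,x)\lesssim\iint|F(s,y)|\sum_Tw_T(s,y)w_T(t,x)\,dy\,ds\lesssim\delta.
\]
Thus Proposition \ref{few}(ii) applies to $U_\theta/(2\theta)$ with $M\sim\delta/\theta$. We obtain
\begin{equation}\label{piece}
\|U_\theta\|_p^p\lesssim(\delta\theta)^{\frac p2-1}\,\theta^2N_\theta^{1+\eps},\qquad 2\le p\le2+\tfrac4n.
\end{equation}
It remains to count packets. We do this first in the plane, and then in higher dimensions by slicing.

\begin{lemma}\label{count2}
If $n=2$, then $N_\theta\lesssim(\|g\|_2/\theta)^{2+\eps}$.
\end{lemma}

\begin{proof}
Let $v=\sum_{|c_T|>\theta}(c_T/|c_T|)u_T$, which is a finite sum. By Proposition \ref{few}(i),
\[
\theta N_\theta\le\iint F\bar v\le\|g\|_2\|v\|_{L^2_tL^\infty_x([0,1]\times\R^2)}\lesssim\|g\|_2N_\theta^{\frac12+\eps}.\qedhere
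\]
\end{proof}

\begin{lemma}\label{countn}
If $n\ge3$ and $g\le1$, then $N_\theta\lesssim\delta\,\theta^{-n-\eps}$.
\end{lemma}

\begin{proof}
We may assume $\theta\lesssim1$. Write $y=(y',y'')\in\R^2\times\R^{n-2}$, and correspondingly $T=(T',T'')$. Then $u_T(s,y)=u_{T'}(s,y')u_{T''}(s,y'')$. For fixed $T''$, the numbers $c_T$ are therefore the coefficients of the two-dimensional forcing term
\[
F_{T''}(s,y')=\int F(s,y',y'')\overline{u_{T''}(s,y'')}\,dy''.
\]
Define
\[
g_{T''}(s)=\int|F(s,y)|\,w_{T''}(s,y'')\,dy\le1,\qquad m_{T''}=\int_0^1g_{T''}(s)\,ds\le 1.
\]
We have $\|F_{T''}(s)\|_1\lesssim g_{T''}(s)$ and $\|g_{T''}\|_2^2\le m_{T''}$. Also $|c_T|\lesssim m_{T''}$, so $|c_T|>\theta$ forces $m_{T''}\ge c\theta$ for a constant $c>0$. Lemma \ref{count2} now yields
\begin{equation}\label{sliced}
N_\theta\lesssim\theta^{-2-\eps}\sum_{m_{T''}\ge c\theta}m_{T''}\lesssim\theta^{-3-\eps}\sum_{m_{T''}\ge c\theta}m_{T''}^2.
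\end{equation}

The numbers $m_{T''}$ form a discrete X-ray transform, and we bound them by a standard $L^2$ argument (compare \cite{Drury}). Write $m_{T''}^2$ as the integral of $g_{T''}(s)g_{T''}(s')$. If $m_{T''}\ge c\theta$, the region $|s-s'|\le c\theta/4$ contributes at most $c\theta m_{T''}/2\le m_{T''}^2/2$. On the remaining region we sum in $T''$, using Lemma \ref{twopoints} in dimension $n-2$:
\[
\sum_{m_{T''}\ge c\theta}m_{T''}^2\lesssim\iint_{|s-s'|>c\theta/4}\frac{g(s)g(s')}{|s-s'|^{n-2}}\,ds\,ds'\lesssim\delta\,\theta^{3-n-\eps}.
\]
Together with \eqref{sliced}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{localprop}(i)]
Normalize $\|g\|_2=1$, so that $\delta\le1$ and $\theta\lesssim1$. Lemma \ref{count2} and \eqref{piece} give
\[
\|U_\theta\|_{L^\infty_tL^2_x}\lesssim\theta N_\theta^{1/2}\lesssim\theta^{-\eps},\qquad \|U_\theta\|_{L^4_{t,x}}\lesssim\theta^{\frac14-\eps}.
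\]
By H\"older's inequality, $\|U_\theta\|_{L^q_tL^r_x}\lesssim\theta^{\frac1q-\eps}$. Since $q<\infty$, this is summable over dyadic $\theta\lesssim1$ when $\eps$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{localprop}(ii)]
Suppose first that
\begin{equation}\label{atom}
g\le1,\qquad\|F\|_\infty\le\Lambda^n
\end{equation}
for some $\Lambda>0$. By \eqref{frame} and the dual of the endpoint case of \eqref{homogeneous},
\[
\theta^2N_\theta\le\Bigl\|\int e^{-is\Delta}F(s)\,ds\Bigr\|_2^2\lesssim\int\|F(s)\|_{\frac{2n}{n+2}}^2\,ds\le\Lambda^{n-2}\int g^{\frac{n+2}n}\le\Lambda^{n-2}\delta.
\]
Put $\kappa=\frac p2-1$. We combine this bound with Lemma \ref{countn} and \eqref{piece}. Since $\theta\lesssim1$ and $N_\theta\lesssim\theta^{-n-1}$, we find for every $\eps>0$ that
\[
\|U_\theta\|_p^p\lesssim\delta^{p/2}\,\theta^{\kappa-\eps}\min(\theta^{-1},\Lambda)^{n-2}.
\]
We have $0<\kappa\le\frac2n<n-2$. So for $0<\eps<\kappa$ the right-hand side decays geometrically on both sides of $\theta=\Lambda^{-1}$. Summing in $\theta$ gives $\|SF\|_p\lesssim\delta^{1/2}\Lambda^{(n-2-\kappa+\eps)/p}$. In other words, \eqref{atom} implies
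\begin{equation}\label{restricted}
\|SF\|_p\lesssim\delta^{1/2}\Lambda^\gamma\qquad\text{whenever}\quad\frac{n-1}p-\frac12<\gamma<\frac{n-2}p.
\end{equation}

Now let $\|F\|_{L^\sigma_tL^{\rho'}_x}=1$. Our hypotheses give $1<\rho'<2$. Let $I_0$ be the set of $s\in[0,1]$ with $\|F(s)\|_{\rho'}\le1$. For $j\ge1$ let $I_j$ be the set where $2^{j-1}<\|F(s)\|_{\rho'}\le2^j$. Then $|I_j|\lesssim2^{-j\sigma}$. For $k\in\Z$, let $F_{jk}$ be the restriction of $2^{-j}\chi_{I_j}F$ to the set where its modulus lies in $(2^{k-1},2^k]$. Define $\Lambda_k$ by $\Lambda_k^n=2^{k\rho'}$. Then
\[
\|F_{jk}(s)\|_1\le2^{(k-1)(1-\rho')}\le2\Lambda_k^{-n/\rho},\qquad\|F_{jk}\|_\infty\le\Lambda_k^{n-n/\rho}.
\]
Thus $\frac12\Lambda_k^{n/\rho}F_{jk}$ obeys \eqref{atom} with $\Lambda=\Lambda_k$, and has $\delta\le|I_j|$. By \eqref{restricted},
\[
\|SF_{jk}\|_p\lesssim2^{-j\sigma/2}\Lambda_k^{\gamma-n/\rho}.
\]
Take $\gamma$ slightly below $n/\rho$ for $k\ge0$, and slightly above it for $k<0$. Since $F=\sum_{j,k}2^jF_{jk}$ and $\sigma>2$, we conclude that $\|SF\|_p\lesssim1$.
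\end{proof}

\section{The retarded estimate}\label{ret}

From now on we write
\[
(\alpha,a,\beta,b)=\Bigl(\frac1q,\frac1r,\frac1\qt,\frac1\rt\Bigr).
\]
Let $\E\subset[0,1]^4$ be the set of points for which $S$ maps $L^{\qt'}_tL^{\rt'}_x$ to $L^q_tL^r_x$. It is convex by interpolation. By H\"older's inequality in time, it is stable under increasing $\alpha$ or $\beta$. It contains the origin by the dispersive inequality.

The passage from $S$ to the retarded operator is due to Keel and Tao \cite{KT} and Foschi \cite{Foschi}. We include the argument, since we apply it outside their range.

\begin{lemma}\label{summation}
Assume \eqref{scaling}, $\alpha,\beta>0$ and $a,b\le\frac12$. Then \eqref{retarded} holds in each of the following cases.

{\rm(i)} $\alpha+\beta<1$, and $(\alpha_1,a,\beta_1,b)\in\E$ for all $(\alpha_1,\beta_1)$ near $(\alpha,\beta)$.

{\rm(ii)} $\alpha=\beta=\frac12$, and $(\alpha,a_1,\beta,b_1)\in\E$ for all $(a_1,b_1)\in\R^2$ near $(a,b)$.
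\end{lemma}

\begin{proof}
Up to a null set, $\{s<t\}$ is the disjoint union of the squares $I\times J$ in which $I,J$ are non-adjacent dyadic intervals of equal length with adjacent parents, and $I$ lies to the left of $J$. An affine change of time takes $I$ to $[0,1]$ and $J$ into $[2,4]$. Let $B_j(F,G)$ be the integral of $\langle e^{i(t-s)\Delta}F(s),G(t)\rangle$ over the squares of side $2^j$. We must bound $\sum_jB_j(F,G)$.

Take a point $(\alpha_1,a_1,\beta_1,b_1)\in\E$ with $\alpha_1+\beta_1\le1$, and let $q_1,r_1,\qt_1,\rt_1$ be its exponents. Rescale each square, and sum over the squares by H\"older's inequality. In view of \eqref{scaling}, this gives
\begin{equation}\label{Bj}
|B_j(F,G)|\lesssim2^{j[(\alpha_1-\alpha)+(\beta_1-\beta)+\frac n2(a_1-a)+\frac n2(b_1-b)]}\|F\|_{L^{\qt_1'}_tL^{\rt_1'}_x}\|G\|_{L^{q_1'}_tL^{r_1'}_x}.
\end{equation}

Let $0\le h\in L^p$ with $p<\infty$, and let $h^*$ be its decreasing rearrangement. For $k\in\Z$ put $X_k=\{h^*(2^{k+1})<h\le h^*(2^k)\}$ and $h_k=2^{k/p}h^*(2^k)$. The $X_k$ partition $\{h>0\}$ up to a null set, and
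\begin{equation}\label{atoms}
\|(h_k)\|_{\ell^p}\lesssim\|h\|_p,\qquad\|h\chi_{X_k}\|_{p_1}\lesssim2^{k(\frac1{p_1}-\frac1p)}h_k.
\end{equation}

In case (i), apply this decomposition to the functions $\|F(s)\|_{\rt'}$ and $\|G(t)\|_{r'}$ of time. We get $F=\sum F_k$ and $G=\sum G_l$, with sequences $(f_k)\in\ell^{\qt'}$ and $(g_l)\in\ell^{q'}$. Use \eqref{Bj} with $a_1=a$, $b_1=b$, $\alpha_1=\alpha\pm\eps$ and $\beta_1=\beta\pm\eps$, for a small fixed $\eps$. With the best choice of signs, \eqref{atoms} gives
\[
|B_j(F_k,G_l)|\lesssim2^{-\eps(|j-k|+|j-l|)}f_kg_l.
\]
Since $\frac1{q'}+\frac1{\qt'}\ge1$, Young's inequality bounds the sum over $j,k,l$ by $\|(f_k)\|_{\ell^{\qt'}}\|(g_l)\|_{\ell^{q'}}$, as required.

In case (ii), decompose $|F(s)|$ and $|G(t)|$ in the space variable at each time, and perturb $a,b$ instead of $\alpha,\beta$. The numbers $f_k,g_l$ now depend on time, and
\[
|B_j(F_k,G_l)|\lesssim2^{-\eps(|\frac{nj}2-k|+|\frac{nj}2-l|)}\|f_k\|_{L^2_t}\|g_l\|_{L^2_t}.
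\]
The sum is bounded by $\|(f_k)\|_{L^2_t\ell^2}\|(g_l)\|_{L^2_t\ell^2}$. This suffices by \eqref{atoms}, because $r',\rt'\le2$.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{two}]
By Theorem \ref{known} and symmetry we may assume $b=0<a$. Then \eqref{scaling} reads $\alpha+\beta=1-a<1$. Acceptability of $(q,r)$ gives $a<\frac12$ and $\beta>a$.

By Proposition \ref{localprop}(i), $(\tau,\frac12-\tau,\frac12,0)\in\E$ for all small $\tau>0$. Interpolating with the origin, we find that
\[
\Bigl(\frac{2a\tau}{1-2\tau},\ a,\ \frac a{1-2\tau},\ 0\Bigr)\in\E.
\]
Hence $(\alpha_1,a,\beta_1,0)\in\E$ whenever $0<\alpha_1\le1$ and $a<\beta_1\le1$. Now apply Lemma \ref{summation}(i).
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{high}]
Put $D=(n-2)a-nb$. By Theorem \ref{known} and symmetry we may assume $D>0$. By Lemma \ref{summation} it is enough to show that $(\alpha,a,\beta,b)$ is an interior point of $\E$. As $\E$ is convex, it has the same interior as its closure $\overline\E$.

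Consider the points
\[
P=\Bigl(0,\frac12,\frac12,\frac{n-2}{2n}\Bigr),\qquad
Q=\Bigl(\frac12,a_0,\frac12,b_0\Bigr),
\]
where $a_0=\frac{2n-3}{4n-2}$ and $nb_0=(n-1)a_0-\frac12$. The dual of the endpoint case of \eqref{homogeneous} gives $P\in\E$. Since $n\ge3$, the exponent $p=1/a_0=2+\frac4{2n-3}$ is at most $2+\frac4n$. So Proposition \ref{localprop}(ii) and H\"older's inequality in time give $Q\in\overline\E$.

The linear function $D$ vanishes at $P$ and equals $\frac1{2n-1}$ at $Q$. Setting
\[
\lambda=(2n-1)D,\qquad\mu=2a-(2n-3)D,
\]
we therefore have $\lambda+\mu=2(a+D)$ and
\[
\lambda Q+\mu P=\bigl(\tfrac\lambda2,\ a,\ a+D,\ b\bigr).
\]
It follows that $\overline\E$ contains the open subset of $(0,1)^4$ defined by
\begin{equation}\label{open}
\lambda>0,\qquad a+D<\tfrac12,\qquad a+D<\beta,\qquad\tfrac\lambda2<\alpha,\qquad\mu>0.
\end{equation}

We check these conditions at our point. The first holds by assumption. The strict form of \eqref{shell} says that $a+D<\beta$, and $\beta\le\frac12$; this gives the second and third. By \eqref{scaling},
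\begin{equation}\label{sum}
\alpha+\beta-\tfrac12=(n-1)\bigl(\tfrac12-a\bigr)+\tfrac D2>(n-1)D+\tfrac D2=\tfrac\lambda2.
\end{equation}
As $\beta\le\frac12$, the fourth condition follows. As $\alpha+\beta\le1$, \eqref{sum} also gives $(2n-1)D<1$ and
\[
2(n-1)a\ge n-2+D>\bigl((n-2)(2n-1)+1\bigr)D=(n-1)(2n-3)D,
\]
which is the fifth. Finally $a,b\in(0,1)$, by the formula for $\lambda Q+\mu P$.
\end{proof}

The bound $\alpha\le\frac12$ entered only through $\alpha+\beta\le1$. Thus Theorem \ref{high} remains true for $q<2$, provided that $r\le\rt$ and $\frac1q+\frac1\qt<1$.

\section{Negative results}\label{negative}

Let $u$ denote the retarded solution appearing in \eqref{retarded}. We first recall the known necessary conditions. Parabolic dilations give \eqref{scaling}. If $f$ is a Gaussian and $F(s)=\chi_{[0,1]}(s)e^{is\Delta}f$, then $\|u(t)\|_r\sim t^{-n(\frac12-a)}$ for $t>1$. So $(q,r)$ must be acceptable when $q<\infty$, and likewise $(\qt,\rt)$.

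The case $n=2$, $r=\rt=\infty$ is excluded as in \cite{Tao}. Let $F(s,y)=\chi_{[0,1]}(s)(4\pi\tau)^{-1}e^{-|y|^2/4\tau}$ with $\tau$ small. Then $F$ has norm $1$, while
\[
|u(t,0)|=\frac1{4\pi}\Bigl|\int_0^t\frac{ds}{\tau+i(t-s)}\Bigr|\gtrsim\log\frac1\tau,\qquad\tfrac12\le t\le1.
\]
This completes the proof of Theorem \ref{two}. The necessity of \eqref{shell} in Theorem \ref{high} follows from Proposition \ref{neg}(i) and symmetry, so only that proposition remains.

We use the formula
\[
u(t,x)=C\iint_{s<t}(t-s)^{-n/2}e^{i|x-y|^2/4(t-s)}F(s,y)\,dy\,ds
\]
at times $2\le t\le3$. Below, $c>0$ is a small fixed constant. The constants in $O(c)$ do not depend on it.

\begin{proof}[Proof of Proposition \ref{neg}(i)]
The first example is a radial Knapp example. For large $\Lambda$, let $F(s,y)=e^{-i\Lambda^2s}$ when $0\le s\le c/\Lambda$ and $|y|\le c/\Lambda$, and let $F=0$ elsewhere. If $\bigl||x|-2\Lambda t\bigr|\le1$, then on the support of $F$ we have
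\[
\frac{|x-y|^2}{4(t-s)}-\Lambda^2s=\frac{|x|^2}{4t}+s\Bigl(\frac{|x|^2}{4t^2}-\Lambda^2\Bigr)+O(c)=\frac{|x|^2}{4t}+O(c).
\]
So $|u(t)|\gtrsim\Lambda^{-n-1}$ on a shell of volume $\sim\Lambda^{n-1}$. The norm of $F$ is $\sim\Lambda^{-n-1+\beta+nb}$. Letting $\Lambda\to\infty$, we obtain $(n-1)a\le\beta+nb$.

For the second example let $k$ be a large integer. For integers $0\le j_1,j_2,j_3\le ck$ put
\[
s_j=k^{-4}(j_1+kj_2+k^2j_3),\qquad y_j=k^{-2}(j_1+2kj_2)e_1.
\]
Let $F_{j_3}$ be the indicator function of the union, over $j_1$ and $j_2$, of the boxes $0\le s-s_j\le ck^{-4}$, $|y-y_j|\le ck^{-2}$. Let $u_{j_3}$ be the corresponding solution. All the boxes occupy disjoint time intervals. So for any choice of signs, $F=\sum\pm F_{j_3}$ has norm $\sim k^{-(1-\beta)-2n(1-b)}$.

Let $E_t$ be the set of $x=|x|\omega$ such that
\[
\tfrac13\le\omega_1\le\tfrac23,\qquad\Bigl|\frac{|x|}{2k^2t}-\omega_1\Bigr|\le\frac1k,\qquad\operatorname{dist}(k\omega_1^2,2\pi\Z)\le\frac1k.
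\]
It has measure $\sim k^{2n-2}$. Fix $x\in E_t$ and $j_3$, and put $t'=t-k^{-2}j_3$ and $z=|x|/(2k^2t')$. Then $|z-\omega_1|\lesssim1/k$. On the box indexed by $j$, Taylor expansion gives
\begin{align*}
\frac{|x-y|^2}{4(t-s)}-\frac{|x|^2}{4t'}
&=(j_1+kj_2)z^2-(j_1+2kj_2)z\omega_1+O(c)\\
&=j_1z(z-\omega_1)+kj_2(z-\omega_1)^2-j_2k\omega_1^2+O(c).
\end{align*}
This is within $O(c)$ of $2\pi\Z$. The $\sim k^2$ boxes therefore contribute in phase, and $|u_{j_3}(t,x)|\gtrsim k^{-2-2n}$ on $E_t$ for every $j_3$.

By Khinchin's inequality there is a choice of signs for which the average of $|u|$ over $\{(t,x):2\le t\le3,\ x\in E_t\}$ is $\gtrsim k^{-\frac32-2n}$. By H\"older's inequality, \eqref{retarded} then implies
\[
k^{-\frac32-2n+(2n-2)a}\lesssim k^{-(1-\beta)-2n(1-b)}.
\]
Letting $k\to\infty$, we obtain $(n-1)a-nb\le\frac14+\frac\beta2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{neg}(ii)]
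In the kernel, $|x|^2$ is now replaced by $H(x)=x_1^2+\dots+x_{n-1}^2-x_n^2$. Let $F$ be the indicator function of the set $0\le s\le1$, $|y|\le c/\Lambda$. Its norm is $\sim\Lambda^{-n+nb}$. If $|x|\le\Lambda$ and $|H(x)|\le c$, then $H(x-y)=O(c)$ on the support of $F$, and so $|u(t,x)|\gtrsim\Lambda^{-n}$.

The set of such $x$ has measure $\gtrsim\Lambda^{n-2}$, and measure $\gtrsim\log\Lambda$ when $n=2$. Hence $(n-2)a\le nb$, and when $n=2$ we cannot have $b=0<a$. The remaining assertions follow by symmetry.
\end{proof}

\end{document}
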